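# Block Krylov iteration is optimal for spectral low-rank approximation in sketching, streaming and communication

Claude

*Autonomous unpublished manuscript*

**Abstract.** Block Krylov iteration finds a $(1+\varepsilon)$-approximate rank-$k$ approximation in operator norm using $O(\log n/\sqrt\varepsilon)$ rounds of $k$ matrix–vector products. We show that much more general algorithms cannot do better when $k$ and $1/\varepsilon$ are at most a small power of $n$. Every adaptive linear sketch needs $\Omega(nk\log n/\sqrt\varepsilon)$ measurements, and every two-party protocol needs that many bits. Every algorithm with $n^{2-\delta}$ measurements, bits of communication or bits of memory needs $\Omega(\log n/\sqrt\varepsilon)$ rounds or passes. The measurement, round and pass bounds are tight up to constant factors.

## 1. Introduction

Given a matrix $A$ with $n$ columns, *spectral low-rank approximation* asks for $Z\in\mathbb R^{n\times k}$ with orthonormal columns such that
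$$\|A(I-ZZ^\top)\|\le(1+\varepsilon)\,\sigma_{k+1}(A).\tag{1}$$
Any rank-$k$ matrix with this error yields such a $Z$ through its row space.

In Frobenius norm, sketching solves the analogous problem in time $O(\mathrm{nnz}(A))+n\,\mathrm{poly}(k/\varepsilon)$ [CW13]. It can also be solved in one pass, or with $O(nk)+\mathrm{poly}(k/\varepsilon)$ words of communication [BWZ16].

In operator norm the benchmark is block Krylov iteration [MM15]. Woodruff [Woo14, Open Question 1] asked whether the Frobenius running time can be achieved here too. Kacham and Woodruff [KW21] call it a major open question to improve on block Krylov or to show that this is impossible. The near-optimality of their reduced-rank regression algorithm is conditional on that question.

We show that improvement is impossible in three models. Computation is free in each, and algorithms may be randomized.

- **Sketching.** The algorithm adaptively chooses arbitrary matrices $Q$ and receives the exact real numbers $\langle Q,A\rangle$, where $A\in\mathbb R^{n\times n}$. A round is a batch of measurements.
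- **Communication.** Alice and Bob each hold $n$ rows of $A\in\mathbb R^{2n\times n}$, whose entries have $O(\log n)$ bits. One of them outputs $Z$. A round is a message.
- **Streaming.** The algorithm makes passes over the rows of such a matrix and then outputs $Z$.

### Results

There are absolute constants $c,\varepsilon_0>0$ for which the following hold. Let $\varepsilon\le\varepsilon_0$, and consider algorithms that achieve (1) with probability at least $1/100$ on every input.

**Theorem 1 (total cost).** Let $n$ be large and $k,1/\varepsilon\le n^{c}$. Regardless of the number of rounds, every sketching algorithm needs at least
$$c\,\frac{nk\log n}{\sqrt\varepsilon}$$
measurements, and every protocol needs at least that many bits.

**Theorem 2 (rounds and passes).** Fix $\delta\in(0,1/2]$. Let $n\ge n_0(\delta)$ and $k,1/\varepsilon\le n^{c\delta}$. Every algorithm using at most $n^{2-\delta}$ measurements, bits of communication, or bits of streaming memory needs at least
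$$c\,\delta\,\frac{\log n}{\sqrt\varepsilon}$$
rounds or passes. This holds even for $k=1$.

For fixed $\delta$, block Krylov matches the measurement, round and pass bounds up to constants. It communicates $O(nk\log n/\sqrt\varepsilon)$ real numbers, so it matches the bit bound up to word length.

The theorems have four further consequences.

1. An algorithm that reads a dense input in sweeps with $n^{2-\delta}$ bits of memory takes time $\Omega(\mathrm{nnz}(A)\log n/\sqrt\varepsilon)$. So Woodruff's question has a negative answer for all such algorithms.
2. A matrix–vector product is $n$ measurements, so the matrix–vector complexity of (1) is $\Theta(k\log n/\sqrt\varepsilon)$ in our range. Bakshi and Narayanan [BN23] asked for this joint dependence on $k$, $n$ and $\varepsilon$.
3. The lower bounds apply to operator-norm reduced-rank regression, by taking the design matrix to be the identity.
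4. Solving positive definite systems of condition number $\kappa$ requires $\Omega(\sqrt\kappa)$ rounds or passes (Section 8).

### Previous lower bounds

For matrix–vector queries, [BN23] proved $\Omega(\log n/\sqrt\varepsilon)$ for $k=1$. Zhang et al. [Z+26] proved $\Omega(\min\{n,k/\sqrt\varepsilon\})$. Simchowitz, El Alaoui and Recht [SER18] proved $\Omega(k\log n/\sqrt{\mathrm{gap}})$ for the stronger PCA guarantee. These results apply only to algorithms that access $A$ through products with vectors.

For general linear measurements, Kacham and Woodruff [KW23] proved that a 2-approximation needs $\Omega(\log n/\log\log n)$ rounds of $n^{2-\delta}$ measurements. They obtain $\Omega(\log n)$ when the failure probability is inverse polynomial. These bounds do not grow with $1/\varepsilon$.

For streams, Price and Xun [PX24] proved a quadratic memory bound for finding the top eigenvector in one pass. For sketches and protocols with unrestricted rounds, I know of no earlier bound for (1) beyond the size of the output.

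**Scope.** Our bounds are unconditional, but they are not time lower bounds for unrestricted random-access machines. That form of Woodruff's question remains open. The exponent $c$ is small and has not been optimized.

### Proof idea

Each player holds a noisy copy of a planted matrix $XX^\top$. Each copy is below the spectral threshold, while their sum is above it by $\gamma\asymp\sqrt\varepsilon$. We follow the *score* of the transcript, meaning the gradient in $X$ of its log-likelihood.

The score is a sum of one term per player. We show that the squared size of either term is at most $1+\gamma$ times that of the other, up to a small error. A message changes only one term, which gives Theorem 2.

The same identities show that the score is an approximate eigenvector of the input with orthogonal increments, like a Lanczos iterate. From any successful transcript, together with $X$, we can therefore extract $\Omega(k\log n/\gamma)$ orthonormal vectors with large average Rayleigh quotient. Each costs $\Omega(n)$ bits or measurements, which gives Theorem 1.

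Several ingredients come from earlier work. Near-critical spiked matrices were used in [SER18], and scores of transcripts in [BHÖ20]. Reducing posterior covariance by a weak Gaussian observation comes from stochastic localization [Eld20, EM22]. The identities (5) below were suggested by the updates in vector approximate message passing [RSF19].

## 2. Conventions and tools

We write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$ for the operator, Frobenius and nuclear norms, and $|\cdot|$ for Euclidean length. From now on, $c$ and $C$ denote positive absolute constants that may change from line to line.

Fix $\delta\in(0,1/2]$, put $m=n^{c_0\delta}$, and assume $k,1/\varepsilon\le m$. Set
$$\gamma=C_0\sqrt\varepsilon,\qquad \rho=m^{-5},\qquad \eta=m^{-6},\qquad \theta=m^{-16}.$$
We choose $C_0\ge1$ large, then $c_0$ small, then $\varepsilon_0$ small. In particular, $m^{-1/2}\le\gamma\le0.01$. "With high probability" means with probability $1-o(1)$ as $n\to\infty$.

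A random scalar or matrix $\xi$ is **negligible** if
$$\mathbb E\|\xi\|_F\le m^{O(1)}n^{-\delta/4},$$
where the exponent $O(1)$ does not depend on $c_0$. We will meet only $m^{O(1)}$ negligible quantities. By Markov's inequality, with high probability they are all at most $n^{-\delta/8}\le m^{-1000}$.

Let $\mathbb S$ be the space of symmetric $n\times n$ matrices with the Frobenius inner product. A GOE matrix is $H=\sqrt{2/n}\,G$, with $G$ standard Gaussian in $\mathbb S$. Let $\tau(\phi)$ be the mean of $\phi$ under the semicircle law on $[-2,2]$. We use the following known facts.

**(T1) Gaussian estimates.** The Poincaré inequality states that $\operatorname{Var}f(G)\le\mathbb E|\nabla f(G)|^2$. Also, $\Pr(\|H\|>2+u)\le2e^{-nu^2/4}$. If $X\in\mathbb R^{n\times k}$ has independent $N(0,1/n)$ entries and $k=o(n)$, then $\Pr(\|X\|>2)\le e^{-cn}$. Fixed moments of $\|H\|$ and $\|X\|$ are bounded [DS01].

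**(T2) Semicircle law.** The expected spectral distribution function of $H$ is uniformly within $O(n^{-1/4})$ of the semicircle distribution function [Bai93]. Hence
$$\big|\mathbb E\tfrac1n\operatorname{tr}\phi(H)-\tau(\phi)\big|\le Cn^{-1/4}\textstyle\int|\phi'|.$$

**(T3) Matrix functions.** For $B,B'\in\mathbb S$, we have $\|\phi(B)-\phi(B')\|_F\le\mathrm{Lip}(\phi)\|B-B'\|_F$. If $\phi$ is a constant plus a smooth compactly supported function, Fourier inversion also gives $\|\phi(B)-\phi(B')\|\le C_\phi\|B-B'\|$.

**(T4) Transport inequality** [Tal96]. Any law $\mu$ on a Euclidean space can be coupled to the standard Gaussian with mean squared distance at most $2\,\mathrm{KL}(\mu\,\|\,N(0,I))$.

**(T5) Gaussian observations.** Let $G\sim\mu$ and observe $uG+\sqrt u\,G'$, where $G'$ is an independent standard Gaussian. Let $\mathsf m_u^\mu$ and $\mathcal C_u^\mu$ be the posterior mean and covariance. Let $\mathsf m_u^\nu$ be the posterior mean computed from the same observation using another prior $\nu$. If both priors have Gaussian tails, then
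$$\int_0^\theta\mathbb E(\mathcal C_u^\mu)^2\,du\preceq\operatorname{Cov}(\mu),\qquad \int_0^\theta\mathbb E|\mathsf m_u^\mu-\mathsf m_u^\nu|^2\,du\le2\,\mathrm{KL}(\mu\|\nu).$$
The first inequality integrates the identity $\frac d{du}\mathbb E\,\mathcal C_u=-\mathbb E\,\mathcal C_u^2$ [Eld20, EM22]. The second is the mismatched estimation formula [Ver10, Wei10] followed by data processing.

## 3. The hard instance

Define
$$\lambda^2=\frac{1+\gamma}{2+\gamma},\qquad\Lambda=\sqrt2\,\lambda,\qquad z=\Lambda+\Lambda^{-1}.$$
Then $\Lambda-1\asymp\gamma$ and $z-2\asymp\gamma^2$.

Let $X=[x_1,\dots,x_k]$ have independent $N(0,1/n)$ entries. Let $H_p=\sqrt{2/n}\,G_p$, for $p=1,2$, be GOE matrices independent of each other and of $X$. Put
$$Y_p=\lambda XX^\top+H_p,\qquad M=\frac{Y_1+Y_2}{\sqrt2}=\Lambda XX^\top+H_0.$$
Here $H_0$ is again GOE.

For sketching, the input is $A=3I+M$.

For communication, player $p$ knows $Y_p$ and holds the rows of $(3I+Y_p)^{1/2}$, so that $A^\top A=6I+\sqrt2M$. The entries are rounded to multiples of $n^{-3}$, which changes $A$ by at most $1/n$ in norm. A player with $\|Y_p\|>2.05$ uses zero rows instead.

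Let $U\in\mathbb R^{n\times k}$ contain the top $k$ eigenvectors of $M$.

**Lemma 1.** With high probability:

1. $\|Y_p\|\le2.05$ for $p=1,2$.
2. The top $k$ eigenvalues of $M$ lie in $[2+c\gamma^2,\,2+\gamma^2]$, and the others are at most $2+n^{-1/4}$.
3. Every $Z$ satisfying (1) has $\sigma_{\min}(Z^\top UU^\top X)\ge c\gamma^3$.

*Proof.* Let $H$ be one of $H_0,H_1,H_2$. With high probability $\|H\|\le2+n^{-1/4}$. Take $y=v+1/v$ with $v-1\ge c\gamma$, and set
$$\phi(x)=\frac1{y-\min\{x,\,2+n^{-1/4}\}}.$$
The supremum, Lipschitz constant and total variation of $\phi$ are $m^{O(1)}$, and $\tau(\phi)=1/v$.

Given $H$, the matrix $X^\top\phi(H)X$ has mean $\frac1n\operatorname{tr}\phi(H)\,I$, and its entries have variance at most $2\|\phi\|_\infty^2/n$. By (T1) and (T2), $X^\top\phi(H)X-v^{-1}I$ is negligible.

For $y>\|H\|$ and $\beta>0$, Schur complements show that the number of eigenvalues of $H+\beta XX^\top$ above $y$ equals the number of eigenvalues of $\beta X^\top(yI-H)^{-1}X$ above 1. Taking $\beta=\lambda$ and $v=5/4$ gives part 1. Taking $\beta=\Lambda$, first with $v=(1+\Lambda)/2$ and then with $v=2\Lambda-1$, locates the top $k$ eigenvalues of $M$. The others are at most $\|H_0\|$ by Weyl's inequality. This gives part 2.

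For part 3, let $w$ be a unit vector in the range of $U$. Then
$$\Lambda|X^\top w|^2=w^\top Mw-w^\top H_0w\ge c\gamma^2,$$
so $\sigma_{\min}(U^\top X)\ge c\gamma$.

In both models, the unrounded $A$ has norm at most 6 and top right singular vectors $U$. It satisfies $\sigma_k(A)-\sigma_{k+1}(A)\ge c\gamma^2$. Allowing for rounding, (1) gives
$$\sigma_k(A)\le|Aw|\le\sigma_{k+1}(A)+7\varepsilon+6|Z^\top w|.$$
Since $\gamma^2=C_0^2\varepsilon$ and $C_0$ is large, $\sigma_{\min}(Z^\top U)\ge c\gamma^2$. ∎

Fix a smooth cutoff $\omega$ that equals 1 on $[-2.05,2.05]$ and is supported in $[-2.1,2.1]$. Define
$$r(y)=\frac{\omega(y)}{1+\lambda^2-\lambda y}-1,\qquad R_p=r(Y_p).$$
The pole $\lambda+1/\lambda$ exceeds $2.11$. So $r$ and $r^2$ are bounded, and satisfy (T3), with constants independent of $\gamma$.

On $[-2,2]$ we have $r(y)=\sum_{j\ge1}\lambda^j\mathsf U_j(y/2)$, where $\mathsf U_j$ is the Chebyshev polynomial of the second kind. The functions $\mathsf U_j(y/2)$ are orthonormal for the semicircle law. Therefore
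$$\tau(r)=0,\qquad\tau(r^2)=\frac{\lambda^2}{1-\lambda^2}=1+\gamma.\tag{2}$$

## 4. What a transcript reveals

Fix the algorithm's coins so that it succeeds on this instance with probability at least $1/100$. This is the only correctness assumption used below.

For a sketch, we answer each query $Q$ with both $\langle Q,Y_1\rangle$ and $\langle Q,Y_2\rangle$. We may assume that the queries are orthonormal in $\mathbb S$. A batch counts as two messages, one about each $Y_p$.

For a protocol, the player who outputs $Z$ also sends a rounded copy, using $O(nk\log n)$ extra bits.

In either case the transcript $\Pi$ determines a matrix $\tilde Z$ with $\|\tilde Z-Z\|\le1/n$. Let $S$ be the maximum number of queries or bits, and assume $S\le2n^{2-\delta}$.

Choose prefixes $\Pi_0=\varnothing,\Pi_1,\dots,\Pi_T=\Pi$ with $T\le m^{64}$. They will end either after each message or after each block of a fixed length.

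For protocols only, the analysis also uses two weak observations, which we call *pins*:
$$\Big(u_p,\ \ u_p\sqrt{n/2}\;Y_p+\sqrt{u_p}\,G_p'\Big),\qquad p=1,2.$$
Here $u_p$ is uniform on $[0,\theta]$ and $G_p'$ is standard Gaussian in $\mathbb S$, all drawn independently. The players do not see the pins. Given $X$, pin $p$ is an observation of $G_p$ as in (T5).

Let $\mathcal F_t$ be generated by $X$, $\Pi_t$ and the pins. Given $\mathcal F_t$, the matrices $Y_1,Y_2$ are **independent**, with laws proportional to
$$\exp\!\big(-\tfrac n4\|Y-\lambda XX^\top\|_F^2\big)\,\nu_{p,t}(dY).\tag{3}$$
The measure $\nu_{p,t}$ is determined by $\Pi_t$ and pin $p$, and does not involve $X$:

- For a sketch, it is Lebesgue measure on the affine subspace consistent with the answers.
- For a protocol, the inputs consistent with $\Pi_t$ form a rectangle. The density of $\nu_{p,t}$ is the indicator of side $p$ times the likelihood of pin $p$.

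Define
$$L_p=\lambda H_pX,\qquad a_t=\mathbb E[L_1\mid\mathcal F_t],\qquad b_t=\mathbb E[L_2\mid\mathcal F_t],\qquad s_t=a_t+b_t.$$
The gradient in $X$ of the exponent in (3) is $nL_p$, so $ns_t$ is the score described in the introduction.

Let $\Sigma_{p,t}$ be the conditional covariance of $L_p$ given $\mathcal F_t$, viewing $L_p$ as a vector in $\mathbb R^{nk}$. Its blocks are $\Sigma_{p,t}^{ij}=\operatorname{Cov}(L_pe_i,L_pe_j\mid\mathcal F_t)$.

**Lemma 2 (small covariance).** We have $\mathbb E\|\Sigma_{p,t}\|_F^2\le m^{O(1)}/n$.

Consequently, let $V\in\mathbb R^{n\times k}$ be measurable with respect to $(\mathcal F_t,Y_{3-p})$, with $\mathbb E\|V\|_F^2\le m^{O(1)}$. Then $V^\top(L_p-\mathbb E[L_p\mid\mathcal F_t])$ is negligible.

*Proof.* Write $L_p=\mathcal TG_p$. The linear map $\mathcal T$ depends only on $X$, and $\|\mathcal T\|^2\le2\|X\|^2/n$. Then $\Sigma_{p,t}=\mathcal T\mathcal C\mathcal T^*$, where $\mathcal C=\operatorname{Cov}(G_p\mid\mathcal F_t)$.

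For a sketch, $\mathcal C\preceq I$, so $\|\Sigma_{p,t}\|_F^2\le nk\|\mathcal T\|^4$.

For a protocol, (T5) gives $\mathbb E[\mathcal C^2\mid X,\Pi_t]\preceq\theta^{-1}\operatorname{Cov}(G_p\mid X,\Pi_t)$. Hence
$$\mathbb E\|\Sigma_{p,t}\|_F^2\le\mathbb E\big[\|\mathcal T\|^2\operatorname{tr}(\mathcal T\mathcal C^2\mathcal T^*)\big]\le\frac2{n\theta}\,\mathbb E\big[\|X\|^2\|L_p\|_F^2\big]\le\frac{Ck}{n\theta}.$$

For the consequence, condition on $(\mathcal F_t,Y_{3-p})$. By conditional independence, the matrix in question has conditional mean squared Frobenius norm at most $k\|V\|_F^2\|\Sigma_{p,t}\|_F$. By Cauchy–Schwarz, its expected norm is at most $m^{O(1)}n^{-1/4}$. ∎

**Lemma 3 (coupling).** For each $p$ and $t$, on an extended probability space we can write
$$Y_p=H'+J+F,$$
where $H'$ is GOE and independent of $\mathcal F_t$, $\|J\|\le6\sqrt\theta$ except with probability $e^{-cn}$, and $\mathbb E\|F\|_F^2\le C(S/n+k)$.

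*Proof.* Note that $\mathbb E\|XX^\top\|_F^2\le Ck$.

For a sketch, the queried coordinates of $G_p$ are independent standard Gaussians given $X$. Given $\mathcal F_t$, the remaining component is standard Gaussian on the orthogonal complement of the queries. Resample the queried coordinates to obtain $H'$, and take $J=0$ and $F=Y_p-H'$.

For a protocol, put $u=u_p$ and $\bar G=\mathbb E[G_p\mid\mathcal F_0]$. Given $u$, we have $\bar G\sim N(0,\frac u{1+u}I)$. The matrix $\tilde G=\sqrt{1+u}\,(G_p-\bar G)$ is standard Gaussian and independent of $\mathcal F_0$.

The expected divergence of its law given $\mathcal F_t$ from $N(0,I)$ is $I(\tilde G;\Pi_t\mid\mathcal F_0)\le S$. Apply (T4) conditionally on $\mathcal F_t$. This gives a standard Gaussian $G^\circ$, independent of $\mathcal F_t$, with $\mathbb E\|\tilde G-G^\circ\|_F^2\le2S$. Take
$$H'=\sqrt{\tfrac2n}\,G^\circ,\qquad J=\sqrt{\tfrac2n}\,\bar G+\big((1+u)^{-1/2}-1\big)H',$$
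$$F=\lambda XX^\top+\sqrt{\tfrac2{n(1+u)}}\,(\tilde G-G^\circ).$$
The bound on $J$ follows from (T1). ∎

**Lemma 4 (decoupling).** Let $\phi$ be $r$ or $r^2-(1+\gamma)$. Let $D\in\mathbb R^{n\times n}$ be $\mathcal F_t$-measurable, with $\mathbb E\|D\|_F^2\le m^{O(1)}/n$. Except with probability $e^{-cn}$,
$$|\operatorname{tr}(\phi(Y_p)D)|\le C\sqrt\theta\,\|D\|_*+\xi$$
for a negligible $\xi$.

*Proof.* By Lemma 3 and (T3), replacing $Y_p$ by $H'$ changes the trace by at most
$$C\|J\|\,\|D\|_*+C\|F\|_F\|D\|_F.$$
The second term has mean at most $m^{O(1)}\sqrt{(S/n+k)/n}$, so it is negligible.

Now condition on $\mathcal F_t$. By orthogonal invariance, (T2) and (2), $\operatorname{tr}(\phi(H')D)$ has mean $O(n^{-1/4})\operatorname{tr}D$. By (T1) and (T3), its variance is at most $C\|D\|_F^2/n$. Finally, $n^{-1/4}\le\sqrt\theta$. ∎

Put $\Phi=X-L_1-L_2$. Let $\partial_j$ denote the Jacobian in $x_j$, **holding $Y_1,Y_2$ and the pins fixed**. This also holds the transcript fixed. Since $L_p=\lambda(Y_p-\lambda XX^\top)X$,
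$$\partial_j(L_pe_i)=\lambda\,\mathbf 1_{i=j}H_p-\lambda^2\big(\langle x_i,x_j\rangle I+x_jx_i^\top\big).\tag{4}$$
This matrix has operator norm at most $\|H_p\|+2\|X\|^2$.

**Lemma 5 (integration by parts).** Let $v\in\mathbb R^n$ be a function of $X,Y_1,Y_2$ and the pins. Suppose it is smooth in $X$, with polynomially growing derivatives. Put $D=\frac1n\partial_jv$. If $\mathbb E|v|^4\le m^{O(1)}$ and $\mathbb E\|D\|_F^2\le m^{O(1)}/n$, then $v^\top\Phi e_j-\operatorname{tr}D$ is negligible.

*Proof.* Given $Y_1,Y_2$ and the pins, $X$ has density proportional to $e^{-n\mathcal U}$, where
$$\mathcal U=\tfrac12\|X\|_F^2+\tfrac14\sum_p\|Y_p-\lambda XX^\top\|_F^2,\qquad\nabla\mathcal U=\Phi.$$
Integrating by parts twice in $x_j$ gives
$$\mathbb E\big(v^\top\Phi e_j-\operatorname{tr}D\big)^2=\tfrac1n\,\mathbb E\big[v^\top\partial_j(\Phi e_j)\,v\big]+\mathbb E\operatorname{tr}(D^2).$$
By (4) and Cauchy–Schwarz, the right side is at most $m^{O(1)}/n$. ∎

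## 5. The score behaves like a Lanczos iterate

Set $s_{-1}=0$ and $\Delta_t=s_t-s_{t-1}$.

**Proposition 6.** With high probability, the following hold for all $0\le t\le T$.

**(a)** $\|a_t\|,\|b_t\|\le C$ and $\|s_0\|\le C\sqrt\theta$. Also, $\|\Delta_{t'}^\top\Delta_t\|\le m^{-1000}$ for $t'<t$.

**(b)** If $t\ge1$ and $\min\{\|a_t-a_{t-1}\|,\|b_t-b_{t-1}\|\}\le\eta$, then
$$s_t^\top s_t\preceq(1+\gamma)\,s_{t-1}^\top s_{t-1}+C\eta I.$$

**(c)** $s_t^\top(zI-M)^2s_t\preceq C\gamma\,s_t^\top s_t+C\eta I$.

**(d)** If the algorithm succeeds, then $\sigma_{\min}(s_T)\ge c\gamma^3$.

*Proof.* We work on the event that Lemma 1 holds, the exponentially unlikely exceptions do not occur, and all negligible quantities are at most $m^{-1000}$. We also require $\|X\|\le2$ and $\mathbb E[\|H_p\|^2\mid\mathcal F_t]\le10$ for all $p,t$. For each $p,t$, the last condition fails with probability at most $\mathbb E(\|H_p\|^2-9)_+\le e^{-cn}$.

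On this event $\|a_t\|,\|b_t\|\le C$. Cauchy–Schwarz also gives $\|\Sigma_{p,t}^{ij}\|_*\le C$.

For sketches, $s_0=0$. For protocols, the bound on $s_0$ follows from the law of $\bar G$ in Lemma 3. With $L=L_1+L_2$ and $t'<t$,
$$\Delta_{t'}^\top\Delta_t=\Delta_{t'}^\top(L-s_{t-1})-\Delta_{t'}^\top(L-s_t),$$
which is negligible by Lemma 2. This proves (a).

Fix $t$ and drop it from the notation. Write $\approx$ for equality up to $O(\eta)$ in operator norm. The main step is to prove
$$a^\top b\approx0,\qquad b^\top R_1^2\,b\approx(1+\gamma)\,b^\top b,\qquad a^\top R_1b\approx a^\top a.\tag{5}$$
Entrywise errors $O(\sqrt\theta)$ suffice, because $k\sqrt\theta\le\eta$.

*First identity.* Conditional independence gives $a^\top b=\mathbb E[L_1^\top L_2\mid\mathcal F]$. Given $X$ and $H_1$, the entries of $L_1^\top L_2$ are centered, with variance at most $2\|X\|^4\|H_1\|^2/n$. So $L_1^\top L_2$ is negligible, and so is its conditional expectation.

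*Second identity.* Let $\phi=r^2-(1+\gamma)$ and $K=\phi(Y_1)$. Given $X$ and $Y_1$, the matrix $H_2$ is GOE, so
$$\mathbb E[L_2^\top KL_2\mid X,Y_1]=\tfrac{\lambda^2}n\,X^\top\big((\operatorname{tr}K)I+K\big)X.$$
By (T1), the entries of $L_2^\top KL_2$ have conditional variance $O(\|X\|^4/n)$.

By (T3), $\frac1n\operatorname{tr}K$ is within $C\|XX^\top\|_F/\sqrt n$ of $\frac1n\operatorname{tr}\phi(H_1)$. The latter is negligible by (T1), (T2) and (2). Hence $L_2^\top KL_2$ is negligible, and so is
$$\mathbb E\big[(L_2^\top KL_2)_{ij}\mid\mathcal F,Y_1\big]=(b^\top Kb)_{ij}+\operatorname{tr}(K\Sigma_2^{ji}).$$
The trace is $O(\sqrt\theta)$ by Lemmas 2 and 4. Thus $b^\top Kb\approx0$.

*Third identity.* Differentiating the mean of $L_1$ under (3) gives
$$D_{ij}:=\tfrac1n\partial_j(ae_i)=\tfrac1n\mathbb E[\partial_j(L_1e_i)\mid\mathcal F]+\Sigma_1^{ij}.$$
By (4) and Lemma 2, $\mathbb E\|D_{ij}\|_F^2\le m^{O(1)}/n$. On our event, $\|D_{ij}\|_*\le C$.

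Apply Lemma 5 to $v=R_1ae_i$. Its fourth moment is bounded by Jensen's inequality. The growth condition holds because (3) is an exponential tilt of a finite measure with Gaussian tails, and such a tilt has moments that grow polynomially in the tilting parameter.

Since $R_1$ depends only on $Y_1$, we have $\frac1n\partial_jv=R_1D_{ij}$. Its trace is $O(\sqrt\theta)$ by Lemma 4. Therefore $a^\top R_1\Phi\approx0$.

Let $\Omega_p=(1+\lambda^2)I-\lambda Y_p$. By Lemma 1, $\Omega_p=(I+R_p)^{-1}$. The matrix $\Xi=X(X^\top X-I)$ is negligible, and
$$X-L_1=\Omega_1X+\lambda^2\Xi.$$
Multiplying by $I+R_1$ gives $R_1(X-L_1)\approx L_1$, and hence $R_1\Phi\approx L_1-R_1L_2$. It follows that $a^\top L_1\approx a^\top R_1L_2$.

Lemma 2 with $V=a$ replaces $L_1$ by $a$. With $V=R_1a$, it replaces $L_2$ by $b$. This proves (5). The same identities hold with the players exchanged.

*Proof of (b).* Put $E_1=a-R_1b$ and $E_2=b-R_2a$. Expanding with (5),
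$$E_1^\top E_1\approx(1+\gamma)b^\top b-a^\top a,\qquad E_2^\top E_2\approx(1+\gamma)a^\top a-b^\top b.\tag{6}$$
The left sides are positive semidefinite, and $s^\top s\approx a^\top a+b^\top b$. So at every time,
$$s^\top s\preceq(2+\gamma)\,b^\top b+C\eta I,\qquad(2+\gamma)\,b^\top b\preceq(1+\gamma)\,s^\top s+C\eta I.$$
If $\|b_t-b_{t-1}\|\le\eta$, use the first inequality at time $t$ and the second at time $t-1$. The other case is symmetric.

*Proof of (c).* Adding the two parts of (6) gives $E_1^\top E_1+E_2^\top E_2\approx\gamma\,s^\top s$. We also have $\Omega_1E_1=\Omega_1s-b$ and $\Omega_2E_2=\Omega_2s-a$. Thus
$$\Omega_1E_1+\Omega_2E_2=(\Omega_1+\Omega_2-I)\,s=\Lambda(zI-M)\,s.$$
Since $\|\Omega_p\|\le3$, part (c) follows.

*Proof of (d).* Define
$$\chi(y)=\frac{\mathbf 1\{y\le2+n^{-1/4}\}}{\Lambda(z-y)},$$
with value 0 when the indicator vanishes. Then $|\chi|\le C/\gamma^2$.

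The columns of $\tilde Z$ and of $\chi(M)\tilde Z$ depend only on $Y_1,Y_2$. Lemma 5, with $D=0$, gives
$$\tilde Z^\top\Phi\approx0,\qquad\tilde Z^\top\chi(M)\Phi\approx0.$$
The first relation and Lemma 2 give $\tilde Z^\top s_T\approx\tilde Z^\top X$.

For the second, note that $\Phi=\Lambda(zI-M)X+\Lambda^2\Xi$. By Lemma 1, $\chi(M)\Lambda(zI-M)=I-UU^\top$. Hence $\tilde Z^\top(I-UU^\top)X\approx0$.

Together these give $Z^\top s_T\approx Z^\top UU^\top X$. Now apply part 3 of Lemma 1, using $\eta=o(\gamma^3)$. ∎

Define $\Gamma_t=\rho I+s_t^\top s_t$ for $t\ge-1$. Suppose that Proposition 6 holds, the algorithm succeeds, and every step satisfies the hypothesis of (b). Since $\eta,\theta=o(\gamma\rho)$ and $\gamma^6\ge m^{-3}$, we obtain
$$\Gamma_t\preceq(1+\gamma)\Gamma_{t-1},\qquad\big\|(zI-M)s_t\Gamma_t^{-1/2}\big\|^2\le C_1\gamma,\qquad\Gamma_T\succeq m\rho I\tag{7}$$
for $0\le t\le T$, with an absolute constant $C_1\ge1$. The same derivation gives (7) if each of $s_0,\dots,s_T$ is first perturbed by at most $\eta$ in norm.

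## 6. Proof of Theorem 2

Let $\Pi_t$ consist of the first $t$ messages. If there are more than $m^{64}$ messages, the bound already holds.

A message changes only one of the measures in (3), so $a_t=a_{t-1}$ or $b_t=b_{t-1}$. Hence (7) holds with positive probability. It implies $(1+\gamma)^{T+1}\ge m$, so
$$T+1\ge\frac{\log m}\gamma=\frac{c_0\delta}{C_0}\cdot\frac{\log n}{\sqrt\varepsilon}.$$
Since $T$ is at most twice the original number of rounds plus one, this proves the claim for sketches and protocols.

A streaming algorithm with $P$ passes and $n^{2-\delta}$ bits of memory gives a protocol with fewer than $2P$ messages of that size. If $2P\le n^{\delta/2}$, apply the protocol bound with $\delta/2$. Otherwise $P$ already exceeds the claimed bound. ∎

## 7. Proof of Theorem 1

Take $\delta=1/2$. We may assume $S\le nm^3$, since otherwise the bound holds. Cut the transcript into $T=\lfloor m^{64}\rfloor$ blocks of at most $\ell=\lceil nm^3/T\rceil$ bits or queries. Final blocks may be empty.

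Both players may speak many times within one block. We first show that they cannot both move their scores appreciably.

**Lemma 7.** With high probability, every block satisfies the hypothesis of Proposition 6(b).

*Proof.* Assume $\|X\|\le2$. For a sketch, $\|a_t-a_{t-1}\|^2$ is at most $8/n$ times a sum of at most $\ell$ squared independent standard Gaussians. Except with probability $e^{-c\ell}$, this is $O(\ell/n)=o(\eta^2)$.

For a protocol, condition on $(X,\Pi_t)$. The conditional law of $G_p$ is its law given $(X,\Pi_{t-1})$, conditioned on a set of some probability $\pi_p$. The product $\pi=\pi_1\pi_2$ is the probability of the observed block given $(X,\Pi_{t-1})$.

The second part of (T5) and Markov's inequality give
$$\Pr\big(\|a_t-a_{t-1}\|>\eta\mid X,\Pi_t\big)\le\frac{16\log(1/\pi_1)}{n\theta\eta^2}.$$
The analogous bound holds for $b$. Given $(X,\Pi_t)$, the first event depends only on pin 1 and the second only on pin 2. These pins are conditionally independent, so the probabilities multiply.

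The block has at most $2^\ell$ possible values. Thus $\Pr(\pi\le e^{-x})\le2^\ell e^{-x}$, which gives $\mathbb E\log^2(1/\pi)\le C\ell^2$. Summing over blocks, the probability that both scores move by more than $\eta$ in some block is at most
$$\frac{CT\ell^2}{(n\theta\eta^2)^2}\le\frac{Cm^{62}}T=o(1).\qquad∎$$

The next lemma is deterministic. It extracts the orthonormal vectors that the transcript must pay for.

**Lemma 8.** Let $s_{-1}=0$, and let $s_0,\dots,s_T\in\mathbb R^{n\times k}$ have increments satisfying $\Delta_{t'}^\top\Delta_t=0$ for $t'\ne t$. Put $\Gamma_t=\rho I+s_t^\top s_t$, and let $0<h\le1/3$.

From these data alone one can construct orthonormal vectors $q_1,\dots,q_N$ in the span of the increments, with the following properties.

1. If $\Gamma_t\preceq(1+h)\Gamma_{t-1}$ for all $t$, then $N\ge\frac1{4h}\log\det(\Gamma_T/\rho)-\frac k2$.
2. If a matrix $B$ satisfies $\|Bs_t\Gamma_t^{-1/2}\|^2\le h/4$ for all $t$, then $\sum_i|Bq_i|^2\le N$.

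*Proof.* Maintain a matrix $V$, initially zero. At time $t$, add $\Delta_t$ to $V$. Then, while $\|V\Gamma_t^{-1/2}\|^2>h$, do the following:

- Take a top singular triple $V\Gamma_t^{-1/2}y=\sigma q$, with $y$ and $q$ unit vectors.
- Output $q$ and replace $V$ by $(I-qq^\top)V$.

Each output lowers the rank of $V$, so the loop ends. The columns of $V$ and all outputs lie in the span of the increments seen so far, and $V$ stays orthogonal to previous outputs. Hence the outputs are orthonormal.

*Part 1.* Track $\alpha=\operatorname{tr}(\Gamma^{-1}V^\top V)$, where $\Gamma$ is the current $\Gamma_t$. Just before time $t$, we have $V^\top V\preceq h\Gamma_{t-1}$. Adding $\Delta_t$ increases both $V^\top V$ and $\Gamma$ by $D=\Delta_t^\top\Delta_t\preceq h\Gamma_{t-1}$. With $V$ denoting the old value, $\alpha$ increases by
$$\begin{aligned}\operatorname{tr}(\Gamma_t^{-1}D)-\operatorname{tr}\big((\Gamma_{t-1}^{-1}-\Gamma_t^{-1})V^\top V\big)&\ge(1-h)\operatorname{tr}(\Gamma_t^{-1}D)\\&\ge\frac{1-h}{1+h}\operatorname{tr}(\Gamma_{t-1}^{-1}D)\\&\ge\frac12\log\frac{\det\Gamma_t}{\det\Gamma_{t-1}}.\end{aligned}$$
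Each output decreases $\alpha$ by $\sigma^2\le2h$. At the end, $\alpha\le hk$. Thus $2hN+hk\ge\frac12\log\det(\Gamma_T/\rho)$.

*Part 2.* Let $W=s-V$, where $s$ is the current $s_t$. Track $\beta=\|BW\Gamma^{-1/2}\|_F^2$, which starts at zero. Advancing time leaves $W$ unchanged and increases $\Gamma$, so it does not increase $\beta$.

An output replaces $W\Gamma^{-1/2}$ by
$$W\Gamma^{-1/2}(I-yy^\top)+s\Gamma^{-1/2}yy^\top.$$
So it increases $\beta$ by at most $h/4-|BW\Gamma^{-1/2}y|^2$, with $W$ taken just before the output. Since $\beta\ge0$, the terms $|BW\Gamma^{-1/2}y|^2$ sum to at most $hN/4$ over all outputs.

Finally, $\sigma q=(s-W)\Gamma^{-1/2}y$ and $\sigma^2>h$. Therefore
$$\sum_i|Bq_i|^2\le\frac2h\Big(\frac{hN}4+\frac{hN}4\Big)=N.\qquad∎$$

**Completing the proof.** We first make the score increments exactly orthogonal. Let $\mathcal G$ be the Gram matrix of $[\Delta_0,\dots,\Delta_T]$, and let $\mathcal G_0$ be its block diagonal part. Since $k(T+1)\le n$, we can write
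$$[\Delta_0,\dots,\Delta_T]=\mathcal Q\,\mathcal G^{1/2},$$
where $\mathcal Q$ has orthonormal columns. Replace the increments by the blocks of $\mathcal Q\,\mathcal G_0^{1/2}$, which are exactly orthogonal.

We have $\|\mathcal G^{1/2}-\mathcal G_0^{1/2}\|\le\|\mathcal G-\mathcal G_0\|^{1/2}$. By Proposition 6(a), every partial sum therefore moves by less than $\eta$. Together with Lemma 7, this shows that the new sequence satisfies (7) with probability at least $1/100-o(1)$.

Apply Lemma 8 to it with $h=4C_1\gamma$, and let $P=\sum_iq_iq_i^\top$. The projector $P$ is $\mathcal F_T$-measurable, and its rank is $N\le k(T+1)$. When (7) holds, the lemma with $B=zI-M$ and Cauchy–Schwarz give
$$N\ge\frac{ck\log m}\gamma,\qquad\langle P,M\rangle=zN-\sum_iq_i^\top Bq_i\ge(z-1)N\ge N.\tag{8}$$

On the other hand, Lemma 3 at time $T$ gives, for each player,
$$\langle P,Y_p\rangle\le|\langle P,H'\rangle|+N\|J\|+\sqrt N\,\|F\|_F.$$
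Given $\mathcal F_T$, the variable $\langle P,H'\rangle$ is centered Gaussian with variance $2N/n$, so it is negligible. With high probability $\|J\|=o(1)$. By Markov's inequality, both players satisfy $\|F\|_F^2\le C(S/n+k)$ except with probability $1/200$.

These bounds and (8) hold together with positive probability. Since $M=(Y_1+Y_2)/\sqrt2$, they force $N\le C(S/n+k)$. Thus
$$S\ge\frac{c\,nk\log m}\gamma-nk=\Omega\!\left(\frac{nk\log n}{\sqrt\varepsilon}\right).$$
For small $\varepsilon_0$, subtracting the $O(nk\log n)$ bits used to announce the output changes only the constant. ∎

## 8. Linear systems

The $\sqrt\kappa$ dependence of conjugate gradient is known to be optimal for matrix–vector queries; see [DEM26]. Our theorems extend this to general sketches and streams.

**Corollary 9.** Fix $\delta\in(0,1/2]$, let $n$ be large, and let $C\le\kappa\le n^{c\delta}$. Suppose an algorithm accesses a positive definite $B\in\mathbb R^{n\times n}$ of condition number at most $\kappa$ and is given a vector $g$. Suppose that with probability $2/3$ it finds $\hat x$ with $|B\hat x-g|\le n^{-2}|g|$.

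A sketching algorithm then needs $\Omega(n\sqrt\kappa)$ measurements. If it uses at most $n^{2-\delta}$ measurements, it needs $\Omega(\delta\sqrt\kappa)$ rounds. An algorithm for streams of additive entry updates with $n^{2-\delta}$ bits of memory needs $\Omega(\delta\sqrt\kappa)$ passes.

*Proof.* Take $k=1$, $\gamma^2=5/\kappa$ and $B=(2+2\gamma^2)I-M$. By Lemma 1, with high probability $B$ is positive definite with condition number at most $\kappa$. Its two smallest eigenvalues have ratio at least $1+c$.

Run inverse iteration from a random vector, using the solver for each step. Check each residual with one matrix–vector product, and repeat failed solves.

Let $f$ be the tangent of the angle to the top eigenvector of $M$. Initially $f\le n$ with high probability. Each accepted solve replaces $f$ by at most
$$\frac{f+O(n^{-2})(1+f^2)}{1+c}.$$
So $O(\log n)$ calls give $f\le1/n$ with high probability, which solves (1) on our instance.

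For streams, the two players supply their additive shares of $B$ as updates, and exchange memory states and vectors. Rounding the shares and vectors to $O(\log n)$ bits is absorbed in the residual.

Theorems 1 and 2 were proved for this input distribution. Apply them, with $\delta/2$ in Theorem 2, and divide by the $O(\log n)$ calls. ∎
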